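\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.78},marginratio={1:1}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathrm P}
\newcommand{\bE}{\mathrm E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ed}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dk}{\frac{\dd k}{(2\pi)^d}}

\begin{document}

\title[Universal diffusion of a passive particle]{Universal diffusion of a passive particle in a critical diffusive environment}
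\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Brownian particle is pushed down the gradient of a stationary solution of the two-dimensional stochastic heat equation or, in any dimension $d\ge1$, of a logarithmically correlated potential with the same relaxation. The coupling is weak but fixed. We prove two theorems. The particle satisfies an invariance principle with no logarithmic correction, and its diffusion constant is exactly that of the environment, independently of the coupling and of the bare diffusion constant. Its mobility at time $t$ vanishes like $(\log t)^{-1/2}$, with an explicit prefactor.
\end{abstract}

\maketitle

\section{Introduction}

The motion of a particle in a time-dependent random environment is well understood when the environment forgets its past quickly, see \cite{RV,BHT} for walks and \cite{KLO,Cho} for tracers in Gaussian flows. Environments that relax through the heat equation keep some memory at every time scale, and fall outside this class. For the walk on the one-dimensional symmetric exclusion process, a central limit theorem holds whenever the walker drifts away from the correlations. The size of the fluctuations at the remaining critical density is listed as an open problem in \cite{CKR}, and the lower bounds of \cite{BHKT} for symmetric walks require faster mixing.

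In this paper we determine the long time behavior of an unbiased particle in a stationary diffusive environment that acts on it at all scales. It turns out that the particle forgets its own parameters and takes on the diffusion constant of the environment.

\bigskip
\textbf{Motivation ---}
Huveneers and Simenhaus \cite{HS} ask how a particle behaves when it slides down a potential $V$ solving the stochastic heat equation. Heuristics and simulations in dimension one \cite{BP,Huv} suggest three properties:
\begin{enumerate}
\item the particle is diffusive, possibly up to a logarithmic correction;
\item its long time behavior does not depend on the strength of the coupling;
\item its mobility, i.e.\ its linear response to a constant force, vanishes.
\end{enumerate}
The proposed explanation is that the particle is carried along by the wells of $V$. In \cite{HS}, this mechanism is established after the noise has been deleted from the heat equation. The potential then becomes smoother with time and is no longer stationary.

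Here the noise is kept. We consider
\begin{equation}\label{eq:model}
\partial_tV=\Delta V+\sqrt2\,(-\Delta)^{\frac{2-d}{4}}\xi,
\qquad
\dd X_t=-\lambda\nabla V(t,X_t)\,\dd t+\sqrt{2\kappa}\,\dd B_t ,
\end{equation}
where $\xi$ is a space-time white noise on $\R\times\R^d$ and $V$ is smoothed at unit scale. For $d=2$, this is the usual stochastic heat equation, and $X$ slides on an Edwards--Wilkinson surface. In every dimension, $V$ is logarithmically correlated and the time correlations of $\nabla V$ decay like $1/t$, so that the problem is critical. For $\kappa>0$ and small fixed $\lambda$, we prove the three properties above in a sharp form: there is no logarithmic correction, the diffusion constant equals $1$, and the mobility is equivalent to an explicit multiple of $(\log t)^{-1/2}$. The one-dimensional equation of \cite{HS}, driven by white noise, has a rougher potential. Its long time behavior is not settled by our results.

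The closest rigorous works treat critical drifts with an additional structure. If the drift is the curl of a Gaussian free field, the law of the environment is invariant for the process seen from the particle, and the diffusivity grows like $\sqrt{\log t}$ \cite{CHT,ABK1}. Bounds of this order persist when the field solves the stochastic heat equation \cite{FW}. If the drift is the gradient of a static logarithmically correlated potential, the particle is reversible, and at weak disorder it is subdiffusive with an anomalous scaling limit \cite{ABK2}. The process \eqref{eq:model} is not reversible and has no known invariant measure. In physics, its diffusion constant was computed to second order in the coupling in \cite{DD}, and its field-theoretic renormalization group was studied in \cite{AGKK}. The leading terms of the flow \eqref{eq:flow} below are one-loop expressions of this kind. Our contribution is to control the remainder at all scales.

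The difficulty is that each scale of the environment changes the law of the path by an amount of order $\lambda$, which does not decrease with the scale. We overcome it by observing that a slowly varying force can be imitated along the path by shifting the noise of the \emph{fast} modes of the environment. Spreading this shift over logarithmically many scales makes its cost tend to zero, and this provides the small parameter. The spreading is borrowed from Mermin--Wagner type arguments \cite{MS}, and trading a perturbation for a shift of the noise is a classical device, see e.g.\ \cite{HM}. Differentiating with respect to a cutoff goes back to \cite{Pol}, and homogenizing one scale at a time is in the spirit of \cite{ABK1,ABK2}.

\bigskip
\textbf{Organization of this paper ---}
Section~\ref{sec:results} contains the two theorems and the flow equations from which they follow. In Section~\ref{sec:env}, we decompose the environment into scales and prove a mixing estimate. Section~\ref{sec:apriori} provides moment bounds and constructs the shift of the noise. The flow equations are derived in Section~\ref{sec:flow}, and the theorems in Section~\ref{sec:thms}. One explicit Gaussian computation is left for Appendix~\ref{app}.

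\section{Definitions and results}\label{sec:results}

Let $d\ge1$ and let $u:\R\times\R^d\to\R^d$ be the centered Gaussian field with covariance
\begin{equation}\label{eq:cov}
\bE\big(u(t,x)\otimes u(0,0)\big)=\int\dk\,\ed^{ik\cdot x}\,\frac{k\otimes k}{|k|^d}\,\ed^{-(1+|t|)|k|^2}.
\end{equation}
Equivalently, $u=-\nabla \ed^{\Delta/2}V$, where $V$ is the solution of \eqref{eq:model} with stationary gradient. Let $\kappa,\lambda>0$ and let $B$ be a standard Brownian motion independent of $u$. For $F\in\R$, the equation
\begin{equation}\label{eq:sde}
X^F_0=0,\qquad \dd X^F_t=\big(\lambda u(t,X^F_t)+Fe_1\big)\dd t+\sqrt{2\kappa}\,\dd B_t
\end{equation}
has a unique global solution. We write $X=X^0$, and we denote coordinates by $X^1,\dots,X^d$. All laws and expectations are taken over both $u$ and $B$.

\begin{theorem}\label{thm:clt}
For all $d\ge1$ and $\kappa>0$, there exist $\lambda_0,c>0$ such that, for every $\lambda\in(0,\lambda_0]$,
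\[
\Big(\frac{X_{\theta T}}{\sqrt T}\Big)_{\theta\ge0}\ \xrightarrow[T\to\infty]{(law)}\ \big(\sqrt2\,W_\theta\big)_{\theta\ge0}
\]
for the topology of uniform convergence on compact sets, where $W$ is a standard Brownian motion. Moreover $\bE|X_t|^2=2dt\,\big(1+O((\log t)^{-c})\big)$ as $t\to\infty$.
\end{theorem}

The second result concerns the mobility $\mu(t)=t^{-1}\partial_F\,\bE(e_1\cdot X_t^F)|_{F=0}$. Let
\[
\beta=\frac{|\mathbb S^{d-1}|}{2d\,(2\pi)^d},\qquad\text{so that }\ \beta=\frac1{2\pi}\ \text{ if } d=1,\qquad \beta=\frac1{8\pi}\ \text{ if } d=2.
\]

\begin{theorem}\label{thm:mob}
Under the same assumptions, $\displaystyle\lim_{t\to\infty}\lambda\,\mu(t)\sqrt{\log t}=\sqrt{2/\beta}$.
\end{theorem}

\begin{remark}
If the time of the environment is multiplied by $\nu>0$, so that $V$ has diffusion constant $\nu$, a time change shows that the particle has diffusion constant $\nu$ for all small $\lambda>0$. For $\lambda=0$ it has diffusion constant $\kappa$.

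If $V$ is smoothed by $\ed^{\ell^2\Delta/2}$ instead of $\ed^{\Delta/2}$, the particle has the law of $(\ell X_{t/\ell^2})_{t\ge0}$. Theorem~\ref{thm:clt} thus also identifies the limit of \eqref{eq:model} when the regularization is removed, with no renormalization of $\lambda$ or $\kappa$.

We do not treat large $\lambda$, the case $\kappa=0$, or the law of the particle in a fixed environment.
\end{remark}

Both theorems come from the study of truncated environments. For $r>0$, let
\[
\Gamma_r(x)=\int\dk\,\ed^{ik\cdot x}\,k\otimes k\,|k|^{4-d}\,\ed^{-(1+r)|k|^2}.
\]
Since $\ed^{-|t||k|^2}=\int_0^\infty(r-|t|)_+|k|^4\ed^{-r|k|^2}\dd r$, the covariance \eqref{eq:cov} equals $\int_0^\infty(r-|t|)_+\Gamma_r(x)\,\dd r$. Let $u_R$ be the Gaussian field obtained by restricting this integral to $r\le R$. It has range of dependence $R$ in time. We call \emph{model $R$} the equation \eqref{eq:sde} with $u_R$ in place of $u$, and we denote its law by $\bP_R$. Model $\infty$ is the original one. We will see that the limits
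\begin{equation}\label{eq:Dg}
D_R=\lim_{T\to\infty}\frac{\bE_R|X_T|^2}{2dT},\qquad
g_R=\lim_{T\to\infty}\frac{\lambda}{T}\,\partial_F\,\bE_R(e_1\cdot X_T^F)\big|_{F=0}
\end{equation}
exist for $1\le R<\infty$. They are the effective diffusion constant and the effective coupling. A dot denotes the derivative with respect to $\log R$, and
\[
\eps=\eps_R=\big(\lambda^{-2}+\log R\big)^{-1}.
\]

\begin{proposition}\label{pro:flow}
There exists $c_0>0$ such that, if $\lambda$ is small enough, $D_R$ and $g_R$ are locally Lipschitz in $R\ge1$ and satisfy, for almost all $R\ge\lambda^{-2}$,
\begin{equation}\label{eq:flow}
\dot D=\beta g^2\,\frac{1-D}{(1+D)^2}+O\big(\eps^{1+c_0}\big),\qquad
\dot g=-\frac{\beta g^3}{(1+D)^2}+O\big(\eps^{3/2+c_0}\big),
\end{equation}
uniformly in $\lambda$ and $R$. Moreover, for some $c,C>0$ and all $R\ge 1$,
\begin{equation}\label{eq:asym}
D_R\le\kappa+3,\qquad |D_R-1|\le C(1+\lambda^2\log R)^{-c},
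\end{equation}
and $g_R\sqrt{\log R}\to\sqrt{2/\beta}$ as $R\to\infty$.
\end{proposition}

The coupling thus goes to zero, but so slowly that $\int g^2\,\dd\log R=\infty$. This leaves enough time for $D$ to reach the zero of the factor $1-D$.

\section{Description of the environment}\label{sec:env}

From now on, $c$ and $C$ are positive constants that depend only on $d$ and $\kappa$, and on $p$ in $L^p$ estimates. The coupling $\lambda$ is assumed small in terms of $d$ and $\kappa$. For a continuous local martingale $M$ started at $0$, we write $\cE(M)=\exp(M-\br M/2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\bE\,\ed^{\theta M_T+\theta'\br M_T}\le\big(\bE\,\ed^{2(\theta^2+\theta')\br M_T}\big)^{1/2}.
\end{equation}

\bigskip
\textbf{Decomposition into scales.}
Let $\zeta$ be a white noise in the variables $(r,s,y)\in(0,\infty)\times\R\times\R^d$, and let $Q_r:\R^d\to\R^d$ have Fourier transform $ik|k|^{2-d/2}\ed^{-(1+r)|k|^2/2}$. For $0\le a\le b\le\infty$, we set
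\[
u_{a,b}(t,x)=\int_{r=a}^b\int_{s=t-r}^t\int_{\R^d}Q_r(x-y)\,\zeta(\dd r,\dd s,\dd y).
\]
This field has covariance $\int_a^b(r-|t|)_+\Gamma_r(x)\,\dd r$, so we may take $u_R=u_{0,R}$. Let $\cF_t$ be generated by $B$ and $\zeta$ up to time $t$.

A field is \emph{admissible} if it is continuous together with its spatial gradient, and grows at most linearly in $x$, locally uniformly in $t$. By Kolmogorov's criterion and standard Gaussian bounds, all the fields used below have admissible versions. A stationary centered Gaussian field $f$ is \emph{slow at scale $a$} if
\begin{equation}\label{eq:slow}
\bE|f(t,x)|^2\le \frac Ca,\qquad \bE|f(t,x)-f(s,y)|^2\le C\,\frac{|t-s|+|x-y|^2}{a^2}.
\end{equation}
We also count the constant field $a^{-1/2}e_1$ as slow at scale $a$. Since $|\Gamma_r|\le C(1+r)^{-3}$ and $|\nabla^2\Gamma_r|\le C(1+r)^{-4}$, the field $u_{a,b}$ is slow at scale $1+a$.

\bigskip
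\textbf{Size of the field along the path.}

\begin{lemma}\label{lem:remove}
Let $w$ be a random admissible field independent of $B$. Let $v$ be an admissible centered Gaussian field independent of $(w,B)$, with $\int_0^T\sup_x\bE|v(t,x)|^2\dd t\le\Theta$ and $\lambda^2\Theta\le c$. Consider the joint law of the environment and of $X|_{[0,T]}$. This law for the drift $\lambda(w+v)$ has a density $\Lambda$ with respect to the law for the drift $\lambda w$ and, under the latter, $\bE\Lambda^2\le1+C\lambda^2\Theta$.
\end{lemma}

\begin{proof}
Given the environment, neither equation explodes. Girsanov's theorem thus gives $\Lambda=\cE(M)_T$ with $M=\lambda(2\kappa)^{-1/2}\int v(t,X_t)\cdot\dd B_t$. By \eqref{eq:CS}, $\bE\Lambda^2\le(\bE\,\ed^{6\br M_T})^{1/2}$. For the drift $\lambda w$, the path is independent of $v$. Jensen's inequality in time then bounds $\bE\,\ed^{6\br M_T}$ by an average of terms $\bE\exp(3\lambda^2\Theta|N|^2/\kappa)$, with $N$ centered Gaussian and $\bE|N|^2\le1$.
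\end{proof}

\begin{lemma}\label{lem:subg}
For all $R\in[1,\infty]$, $a\in[0,R)$ and $t\ge0$, we have $\bE_R\exp\big(c(1+a)|u_{a,R}(t,X_t)|^2\big)\le2$.
\end{lemma}

\begin{proof}
Let first $a\le b\le R$ with $1+b\le2(1+a)$, and let $v$ be the part of $u_{a,b}$ generated by the noise after time $t-b$. It vanishes before time $t-b$ and coincides with $u_{a,b}$ at time $t$. Lemma~\ref{lem:remove} applies on $[0,t]$ with $\Theta=C$. Once $v$ is removed from the drift, $v(t,X_t)$ is Gaussian with variance at most $C/(1+a)$. The Cauchy--Schwarz inequality gives the claim for $u_{a,b}$. We conclude by summing the sub-Gaussian norms over dyadic values of $1+a$.
\end{proof}

In particular, uniformly in $R$,
\begin{equation}\label{eq:ballistic}
\|X_t-X_s\|_p\le C\big(|t-s|^{1/2}+|t-s|\big).
\end{equation}

\bigskip
\textbf{Loss of memory.}
Let $R<\infty$. The part of $u_R$ generated by the noise before time $0$ vanishes for $t\ge R$. We may replace it by any admissible field $b$ that vanishes for $t\ge R$. We call $b$ the \emph{initial field}, and denote the resulting law by $\bP_R^b$. The \emph{state} $\eta_t$ is defined as follows: $\eta_t(s,x)$, $s\ge0$, is the value at $(t+s,X_t+x)$ of the part of the field that is not generated by the noise after time $t$. Given $\cF_t$, the future noise, recentered at $(t,X_t)$, is a new white noise. Hence $\eta$ is a Markov process and, given $\cF_t$, the recentered future has law $\bP_R^{\eta_t}$. Let $\tv_R(t)$ be the supremum over $b,b'$ of the total variation distance between the laws of $\eta_t$ under $\bP^b_R$ and $\bP^{b'}_R$.

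We fix a large constant $L\ge5$, to be chosen in Section~\ref{sec:apriori} in terms of $d$ and $\kappa$.

\begin{proposition}\label{pro:mix}
For all $1\le R<\infty$ and $t\ge0$, we have $\tv_R(t)\le4\cdot2^{-t/R}$.
\end{proposition}

\begin{proof}
As $\tv_R$ is submultiplicative, it is enough to show that $\tv_R(2R)\le1/4$. We argue by induction on $\lfloor\log_LR\rfloor$. Let $r=R/L$ if $R\ge L$, and $r=0$ otherwise. Let $v$ be the part of $u_{r,R}$ generated by the noise after time $0$. By Lemma~\ref{lem:remove}, removing $v$ from the drift changes the law on $[0,3R]$ by a density $\Lambda$ with
\begin{equation}\label{eq:Lambda}
\bE\Lambda^2\le1+C\lambda^2L,\qquad\text{uniformly in } b.
\end{equation}
Once $v$ is removed, the particle follows model $r$ from time $R$ on, with some initial field, because $b$ has expired. The field $\eta_{2R}$ is then the sum of two terms. The first is the state of model $r$ after a time $R$, and it vanishes if $r=0$. The second is the contribution of $v$. Since $v$ is independent of the path and invariant in law under spatial shifts, this term is independent of the first and its law does not depend on $b$. Therefore $\tv_R(2R)\le C\lambda\sqrt L+4\cdot2^{-L}\le1/4$.
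\end{proof}

It follows that $\eta$ has a unique invariant law, which it approaches at the rate $\tv_R(t)$. By uniqueness, this law is invariant under the orthogonal group. In particular, the increments of $X$ are centered, both in the stationary regime and under $\bP_R$.

We allow an auxiliary stationary field $f$, independent of $(\zeta,B)$ and with range of dependence $R$ in time. A real process $U$ is an \emph{additive functional} of model $R$ if, for $t\ge R$ and $0\le s\le R$, the increment $U_{t+s}-U_t$ is a function, not depending on $t$, of $\eta_{t-R}$ and of $(\zeta,B,f)$ on $[t-R,t+s]$, recentered at time $t-R$. We write $\cum$ for joint cumulants.

\begin{lemma}\label{lem:cum}
Consider model $R$ with a possibly random initial field, and let $t_0\ge0$. Let $U^1,\dots,U^n$, $n\le4$, be additive functionals with $\|U^i_{t+s}-U^i_t\|_8\le a_i$ for all $t\ge t_0$ and $0\le s\le R$. There exists a number $\mathsf k$, independent of $t_0$ and of the initial field, such that for all $T\ge0$,
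\[
|\mathsf k|+\big|\cum\big(U^1_{t_0+T}-U^1_{t_0},\dots,U^n_{t_0+T}-U^n_{t_0}\big)-\mathsf k\,T/R\big|\le C\,a_1\cdots a_n .
\]
\end{lemma}

\begin{proof}
Take $a_i=1$ and cut $[t_0,\infty)$ into blocks of length $R$. The recentered restrictions of $f$ to distant time intervals are independent of each other and of $(\zeta,B)$. By Proposition~\ref{pro:mix}, given the first $j$ blocks, the law of the increments from block $j+l$ on is thus within $C2^{-l}$ of the stationary law. The stationary increments obey the same $L^8$ bounds, by Fatou's lemma.

Consider the cumulant of $n$ block increments, whose indices have minimum $j$ and largest gap $l$. Products of at most four increments are bounded in $L^2$, and cumulants of independent groups vanish. Hence this cumulant is $O(2^{-l/2})$, and it differs from its stationary value by $O(2^{-\max(j,l)/2})$. Summing over the indices gives the claim, with $\mathsf k$ the sum of the stationary cumulants with one index fixed. A last incomplete block contributes $O(1)$.
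\end{proof}

By Girsanov's theorem, $\partial_F\bE_R(e_1\cdot X_T^F)|_{F=0}=(2\kappa)^{-1/2}\bE_R(X_T^1B_T^1)$. Lemma~\ref{lem:cum} and \eqref{eq:ballistic} thus show that the limits \eqref{eq:Dg} exist. In model $1$, Lemmas~\ref{lem:subg} and~\ref{lem:cum} give $\bE_1|\int_0^Tu_1(t,X_t)\dd t|^2\le C(T+1)$, whence
\begin{equation}\label{eq:init}
|D_1-\kappa|\le C\lambda,\qquad|g_1-\lambda|\le C\lambda^2 .
\end{equation}

\section{Moment bounds and shift of the noise}\label{sec:apriori}

For $R\ge1$, we introduce the hypothesis
\[
\cH(R):\qquad D_r\le\kappa+3\quad\text{for all }1\le r\le R/L .
\]
It will be shown in Section~\ref{sec:flow} to hold for every $R$.

\begin{proposition}\label{pro:mom}
Assume $\cH(R)$. Let $\bar R\in[1,\infty]$, $p\ge1$ and $0\le s\le t$. If $t-s\le R$ or $\bar R\le R$, then $\|X_t-X_s\|_p\le C\sqrt{t-s}$ under $\bP_{\bar R}$.
\end{proposition}

\begin{proof}
The main point is that, for a suitable constant $A$ and all $r\in[1,R]$,
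\begin{equation}\label{eq:U}
\sup_b\,\sup_{0\le s\le r}\bE_r^b\exp\Big(\frac{|X_{2r+s}-X_{2r}|}{A\sqrt r}\Big)\le2 .
\end{equation}

\medskip
1. Suppose that \eqref{eq:U} holds for some $r$, and put $a=A\sqrt r$. Let $Y=X_{t+T}-X_t$ with $t\ge2r$. We claim that, for every $b$ and $0\le\theta\le c/a$,
\begin{equation}\label{eq:long}
\bE^b_r\,\ed^{\theta|Y|}\le C\exp\big(C\theta^2a^2T/r\big),\qquad \bE_r^b|Y|^2\le2dD_rT+Ca^2,
\end{equation}
with constants that do not depend on $A$ or $L$.

The second bound follows from the Markov property and Lemma~\ref{lem:cum}, since the stationary increments are centered. For the first, H\"older's inequality lets us consider one coordinate and discard a last incomplete block. Let $Y_j$ be the increment on $[t+jr,t+(j+1)r]$, and write $\bE(Y_j\,|\,\cF_{t+(j-2)r})=\phi(\eta_{t+(j-2)r})$. By \eqref{eq:U}, $|\phi|\le Ca$, and $\phi$ has stationary mean zero. Along each residue class modulo $3$, the variables $Y_j-\phi(\eta_{t+(j-2)r})$ are martingale differences, with conditional exponential moments at scale $a$. By Proposition~\ref{pro:mix}, the Poisson equation for $\phi$ and the chain $(\eta_{t+jr})_j$ has a solution bounded by $Ca$. Hence $\sum_j\phi(\eta_{t+(j-2)r})$ is a martingale with increments bounded by $Ca$, up to an error bounded by $Ca$. Each of these four martingales satisfies the first bound in \eqref{eq:long}, and so does $Y$ by H\"older's inequality.

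\medskip
2. We prove \eqref{eq:U} at a scale $R_1\le R$, by induction on $\lfloor\log_LR_1\rfloor$. Remove $v$ from the drift as in the proof of Proposition~\ref{pro:mix}, and let $\Xi=2|X_{2R_1+s}-X_{2R_1}|/(A\sqrt{R_1})$. By \eqref{eq:Lambda} and the Cauchy--Schwarz inequality, it suffices to show that $\bE\,\ed^\Xi\le2$ after this removal. If $R_1<L$, the increment is Brownian and this holds for $A$ large. Otherwise, the particle follows model $r=R_1/L$ from time $R_1$ on. For $L$ large, \eqref{eq:long} and $\cH(R)$ give
\[
\bE\,\ed^{2\Xi}\le C,\qquad \bE\,\Xi^2\le 8d(\kappa+3)A^{-2}+CL^{-1},
\]
with $C$ independent of $A$ and $L$. Thus $\bE\,\ed^\Xi\le1+\|\Xi\|_2\|\ed^\Xi\|_2\le2$ for $A$ and $L$ large. This fixes these two constants.

\medskip
3. We turn to $\bP_{\bar R}$ and put $r=t-s$. If $r\le1$, we use \eqref{eq:ballistic}. Let $1\le r\le\min(R,\bar R)$ and assume first that $s\ge2r$. Let
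\[
M=\frac{\lambda}{\sqrt{2\kappa}}\int_{s-2r}^{\,\cdot} u_{r,\bar R}(t',X_{t'})\cdot\dd B_{t'} .
\]
Lemma~\ref{lem:subg} and Jensen's inequality give $\bE\,\ed^{3\br M_t}\le2$. Under $\tilde\bP=\cE(-M)_t\,\bP_{\bar R}$, the particle follows model $r$ on $[s-2r,t]$. Hence, by \eqref{eq:CS} and \eqref{eq:U},
\[
\bE|X_t-X_s|^p\le\big(\tilde\bE|X_t-X_s|^{2p}\big)^{1/2}\big(\bE\,\ed^{M_t+\br M_t/2}\big)^{1/2}\le Cr^{p/2}.
\]
If $s<2r$, we apply this to the intersections of $[s,t]$ with the intervals $[(2/3)^{j+1}t,(2/3)^jt]$, and sum over $j\ge0$. Finally, if $\bar R\le R$ and $r\ge\bar R$, we treat the part of $[s,t]$ before time $2\bar R$ as above. For the rest we use \eqref{eq:long} in model $\bar R$, with $\theta=c/\sqrt r$.
\end{proof}

We come to the key construction. Adding a field $f$ to $u$ amounts to shifting $B$, at an entropy cost $\lambda^2|f|^2/4\kappa$ per unit time. If $f$ is slow, the same effect on the path can be obtained at a much lower cost. We fix a number $\delta\in(0,1/60]$, to be chosen in Section~\ref{sec:flow}; constants may depend on it. We write $f_t=f(t,X_t)$.

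\begin{proposition}\label{pro:shift}
For every $R\ge1$ there exists $\sigma=\sigma_R$, with $c\eps\le\sigma^2\le C\eps^{1-6\delta}$, such that the following holds in every model $\bar R\in[\max(1,\eps^{1/2}R),\infty]$. There is a Brownian motion $S$ with covariance $\sigma^2I$ and, for every admissible field $f$ independent of the noises that drive model $\bar R$, a local martingale $N(f)$, linear in $f$ and orthogonal to $S$, such that
\[
M(f)=\int_0^{\,\cdot} f_t\cdot\dd S_t+N(f)
\]
has the following properties.

\smallskip
\noindent{\rm(a)} Under $\cE(M(f))_T\,\bP_{\bar R}$, the pair $(X,\,S-\sigma^2\int_0^{\,\cdot} f_t\,\dd t)$ has, on $[0,T]$, the law of $(X,S)$ for the drift $\lambda(u_{\bar R}+f)$.

\smallskip
\noindent{\rm(b)} If $\cH(R)$ holds and $f$ is slow at scale $a\ge\eps^{1/2}R$, then for all $t\ge0$ and $p\ge1$,
\[
\big\|\big(\br{N(f)}_{t+R}-\br{N(f)}_t\big)^{1/2}\big\|_p\le C\eps^5(R/a)^{1/2}.
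\]
\end{proposition}

\begin{proof}
If $\log R\le\lambda^{-2}$, we take $S=\lambda(2\kappa)^{-1/2}B$ and $N=0$. Assume now that $\log R>\lambda^{-2}$, so that $1/2\le\eps\log R\le1$ and $\bar R\ge\sqrt R$.

\medskip
1. Let $n=\lceil5/\delta\rceil$. Choose a smooth real function $\chi$ supported in $[1,2]$, with $\int\chi(z)z^{d+1+l}\dd z=0$ for $1\le l<n$, and normalized so that
\[
G(x)=\int\dk\,\ed^{ik\cdot x}\,k\otimes k\,\chi(|k|)
\]
satisfies $G(0)=I$. Then $G$ is bounded and $|G(x)-I|\le C|x|^n$. Put $\alpha=2/\log R$, $K=\eps^{-\delta}$ and $\ell_r=K\sqrt r$. For $1\le r\le\sqrt R$, let $w_r:\R^d\to\R^d$ have Fourier transform
\[
\hat w_r(k)=-i\alpha r^{-2}\ell_r^{d+2}\,k\,\chi(\ell_r|k|)\,|k|^{d/2-2}\,\ed^{(1+r)|k|^2/2}.
\]
The exponential factor is bounded on the support of $\hat w_r$. Therefore
\begin{equation}\label{eq:w}
\int Q_r(x-y)\otimes w_r(y)\,\dd y=\frac{\alpha}{r^2}\,G\Big(\frac x{\ell_r}\Big),\qquad \|w_r\|_{L^2}^2\asymp\frac{\alpha^2\ell_r^6}{r^4}=\frac{\alpha^2K^6}{r}.
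\end{equation}
We define
\[
S_t=\int_{s=0}^t\int_{r=1}^{\sqrt R}\int_{\R^d}w_r(y-X_s)\,\zeta(\dd r,\dd s,\dd y).
\]
By isotropy and L\'evy's theorem, $S$ is a Brownian motion with covariance $\sigma^2I$, where $\sigma^2\asymp\alpha K^6\asymp\eps^{1-6\delta}$. We also define
\[
\rho_t=f_t-\alpha\int_1^{\sqrt R}\frac{\dd r}{r^2}\int_{(t-r)_+}^tG\Big(\frac{X_t-X_s}{\ell_r}\Big)f_s\,\dd s,\qquad N(f)=\frac\lambda{\sqrt{2\kappa}}\int_0^{\,\cdot}\rho_t\cdot\dd B_t .
\]

\medskip
2. We prove (a). Condition on $f$, and stop when $X$ leaves a large ball, so that $\br{M(f)}_T$ is bounded. By Girsanov's theorem, under the new measure,
\[
\tilde\zeta=\zeta-\mathbf 1_{\{1\le r\le\sqrt R,\ s>0\}}\,w_r(y-X_s)\cdot f_s\,\dd r\,\dd s\,\dd y,\qquad \tilde B=B-\frac\lambda{\sqrt{2\kappa}}\int_0^{\,\cdot}\rho_t\,\dd t
\]
are an independent white noise and Brownian motion. Let $\tilde u_{\bar R}$ be built from $\tilde\zeta$. By \eqref{eq:w}, $u_{\bar R}(t,X_t)=\tilde u_{\bar R}(t,X_t)+f_t-\rho_t$, and hence
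\[
\dd X_t=\lambda(\tilde u_{\bar R}+f)(t,X_t)\,\dd t+\sqrt{2\kappa}\,\dd\tilde B_t .
\]
Moreover $S-\sigma^2\int f_t\,\dd t$ is obtained from $\tilde\zeta$ as $S$ is from $\zeta$. The last equation does not explode, so the stopping can be removed.

\medskip
3. We prove (b). For $t\ge\sqrt R$, the weight $\alpha r^{-2}\dd r\,\dd s$ in the definition of $\rho_t$ has total mass $1$. Thus $\rho_t$ is an average of terms
\[
(f_t-f_s)+\big(I-G((X_t-X_s)/\ell_r)\big)f_s,\qquad 0\le t-s\le r\le\sqrt R .
\]
As $f$ is independent of $X$, \eqref{eq:slow} and Proposition~\ref{pro:mom} give
\[
\|\rho_t\|_p\le Ca^{-1/2}\big((\sqrt R/a)^{1/2}+K^{-n}\big)\le Ca^{-1/2}\eps^5,
\]
where we used $R\ge\ed^{1/(2\eps)}$. For $t\le\sqrt R$ we simply have $\|\rho_t\|_p\le Ca^{-1/2}$. These times contribute at most $CR^{1/4}a^{-1/2}\le C\eps^5(R/a)^{1/2}$.
\end{proof}

By construction, the coordinates of $S$ are additive functionals, and $S$ transforms like $X$ under the orthogonal group. In model $R$, the processes $M(f)$ and their brackets are additive functionals when $f$ is constant or is the auxiliary field of Section~\ref{sec:env}.

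\section{Proof of Proposition~\ref{pro:flow}}\label{sec:flow}

\textbf{Derivative with respect to the cutoff.}
Let $R\ge1$. Let $f$ be a centered Gaussian field, independent of $(\zeta,B)$, with covariance $R(R-|t|)_+\Gamma_R(x)$. It is slow at scale $R$. In model $R$, we set $M=M(f)$, $M'=M(R^{-1/2}e_1)$ and
\[
H=\tfrac12\big(M^2-\br M\big),\qquad H'=HM'-M\br{M,M'} .
\]
These are the coefficients of $\theta^2$ and of $\theta^2F$ in $\cE(\theta M+FM')$. For $\tau\ge0$, let
\[
\cA(\tau)=R^{-1}\,\bE_R\big(|X_{\tau R}|^2H_{\tau R}\big),\qquad \cB(\tau)=R^{-1/2}\,\bE_R\big(X^1_{\tau R}H'_{\tau R}\big).
\]

\begin{lemma}\label{lem:deriv}
If $\cH(R_1)$ holds, then $D$ and $g$ are Lipschitz on $[1,R_1]$. For almost all $R\le R_1$ and all $\tau\ge0$,
\[
|\dot D_R|+|\cA(\tau)-2d\dot D_R\,\tau|\le C\sigma^2,\qquad |\dot g_R|+|\cB(\tau)-\dot g_R\,\tau|\le C\sigma^3 .
\]
\end{lemma}

\begin{proof}
1. Fix $T$, and put $m_R=\bE_R|X_T|^2$ and $n_R=\lambda\,\partial_F\bE_R(e_1\cdot X_T^F)|_{F=0}$. Let $f^h=u_{R,R(1+h)}$ and $M^h=M(f^h)$. Proposition~\ref{pro:shift}(a) gives
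\[
m_{R(1+h)}=\bE_R\big(|X_T|^2\,\cE(M^h)_T\big),\qquad
n_{R(1+h)}=\sqrt R\;\bE_R\big(X_T^1\,\cE(M^h)_T\,(M'_T-\br{M^h,M'}_T)\big).
\]
Up to constants that depend on $R$ and $T$, locally uniformly, $\br{M^h}_T$ is bounded by $\int_0^T|f^h_t|^2\dd t$. Given $X$, the process $f^h_t$ is Gaussian with variance $O(h)$. By Jensen's inequality and \eqref{eq:CS}, $h^{-1}\br{M^h}_T$ and $h^{-1/2}|M^h_T|$ thus have a bounded exponential moment. Together with \eqref{eq:ballistic}, this allows us to expand the exponentials in powers of $f^h$. The odd terms have mean zero, and the terms beyond the second order contribute $O(h^2)$.

The spectral density of $h^{-1/2}f^h$ converges in $L^1$ to that of $f$ as $h\downarrow0$. These fields can therefore be coupled so that $\sup_{t,x}\bE|h^{-1/2}f^h(t,x)-f(t,x)|^2\to0$. We conclude that $m$ and $n$ are locally Lipschitz, with right derivatives
\begin{equation}\label{eq:mn}
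\dot m_R=R\,\cA(T/R),\qquad \dot n_R=R\,\cB(T/R).
\end{equation}

\medskip
2. The variables $X$, $M$, $M'$ and $\br{M,M'}$ are centered, and $\bE M^2=\bE\br M$. By the symmetry $f\to-f$, $M$ is uncorrelated with $X$ and $M'$. Hence, at any time,
\begin{align*}
2\,\bE\big((X^i)^2H\big)&=\cum(X^i,X^i,M,M)-\cum(X^i,X^i,\br M),\\
2\,\bE(X^1H')&=\cum(X^1,M,M,M')-\cum(X^1,\br M,M')-2\cum(X^1,M,\br{M,M'}).
\end{align*}
We use Propositions~\ref{pro:mom} and~\ref{pro:shift}(b) and the Burkholder--Davis--Gundy inequality. On a time interval of length at most $R$, the increments have $L^8$ norm at most $C\sqrt R$ for $X$, $C\sigma$ for $M$ and $M'$, and $C\sigma^2$ for the brackets. Lemma~\ref{lem:cum} yields $\cA(\tau)=\mathsf a_R\tau+O(\sigma^2)$ and $\cB(\tau)=\mathsf b_R\tau+O(\sigma^3)$, with $|\mathsf a_R|\le C\sigma^2$ and $|\mathsf b_R|\le C\sigma^3$. We integrate \eqref{eq:mn} in $\log R$, divide by $T$ and let $T\to\infty$. By bounded convergence, $2dD$ and $g$ are primitives of $\mathsf a$ and $\mathsf b$.
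\end{proof}

\bigskip
\textbf{Gaussian approximation.}
Let $R\ge\lambda^{-2}$ and assume $\cH(R)$. Put $R'=\eps^{1/2}R\ge1$. With $S$ and $\sigma$ associated to $R$, define
\[
Z_t=(\hat X_t,\hat S_t)=R^{-1/2}\big(X_{tR},\,\sigma^{-1}S_{tR}\big),\qquad D'=D_{R'},\qquad g'=\lim_{T\to\infty}T^{-1}\bE_{R'}(X^1_TS^1_T).
\]
By Lemma~\ref{lem:cum} and isotropy, the asymptotic covariance of $Z$ per unit time in model $R'$ is
\[
\Sigma=\begin{pmatrix}2D'I&(g'/\sigma)I\\(g'/\sigma)I&I\end{pmatrix}.
\]
Let $\bar Z=(\bar X,\bar S)$ be a Brownian motion with covariance $\Sigma$. Proposition~\ref{pro:shift}, applied to a constant field, shows that $|g'-g_{R'}|\le C\eps^5$. For $r\in[R',R]$ we have $\eps_r\le2\eps$, and $\log(R/R')=\frac12\log(1/\eps)$. Proposition~\ref{pro:mom}, the positivity of $\Sigma$ and Lemma~\ref{lem:deriv} thus give
\begin{equation}\label{eq:primes}
D'\le C,\qquad |g'|\le C\sigma,\qquad|D'-D_R|\le C\eps^{4/5},\qquad|g'-g_R|\le C\eps^{5/4}.
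\end{equation}

\begin{lemma}\label{lem:gauss}
There exists a numerical constant $m\ge1$, independent of $\delta$, with the following property. Let $\bar R\in\{R,\infty\}$, $\tau\ge1$ and $t_1,\dots,t_J\in[0,\tau]$. Let $\Phi$ be a $C^3$ function on $(\R^{2d})^J$, bounded by $(1+|z|)^4$ together with its partial derivatives up to order three. Then
\[
\big|\bE_{\bar R}\Phi(Z_{t_1},\dots,Z_{t_J})-\bE\,\Phi(\bar Z_{t_1},\dots,\bar Z_{t_J})\big|\le C(J\tau)^m\eps^{1/16}.
\]
\end{lemma}

\begin{proof}
We write $\lesssim$ for bounds up to a factor $C(J\tau)^m$. By Proposition~\ref{pro:mom}, $\|Z_t-Z_s\|_p\le C|t-s|^{1/2}$ for $|t-s|\le1$, in both models $\bar R$ and $R'$. Hence, in what follows, changing the arguments of $\Phi$ by $\epsilon'$ in $L^2$ costs $\lesssim\epsilon'$, and changing their law by $\epsilon'$ in total variation costs $\lesssim\sqrt{\epsilon'}$.

\medskip
1. We first pass from model $\bar R$ to model $R'$. Apply Proposition~\ref{pro:shift} in model $R'$ to the field $v=u_{R',\bar R}$, which is slow at scale $R'$. Since $\sigma^2\le C\eps^{9/10}$,
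\[
\bE_{R'}\br{M(v)}_{\tau R}\le C\tau\sigma^2R/R'\le C\tau\eps^{2/5}.
\]
Half of this quantity is the relative entropy of $\bP_{R'}$ with respect to $\cE(M(v))_{\tau R}\,\bP_{R'}$. By Pinsker's inequality, their total variation distance is $\lesssim\eps^{1/5}$. The correction to $\hat S$ in Proposition~\ref{pro:shift}(a) is $\sigma R^{-1/2}\int v_t\,\dd t$, and its $L^p$ norm is at most $C\tau\sigma\eps^{-1/4}\lesssim\eps^{1/5}$. Therefore $|\bE_{\bar R}\Phi-\bE_{R'}\Phi|\lesssim\eps^{1/10}$.

\medskip
2. In model $R'$, the mixing time of $Z$ is $\eps^{1/2}$. Let $\ell=\eps^{1/8}$ and $n=\lceil\tau/\ell\rceil$. For $0\le i<n$, let $Y_i$ be the increment of $Z$ on $[i\ell+\eps^{3/8},(i+1)\ell]$. Replacing $Z_{t_j}$ by $\sum_{i<t_j/\ell}Y_i$ creates an error at most $C(n\eps^{3/16}+\ell^{1/2})\lesssim\eps^{1/16}$ in $L^p$. By Proposition~\ref{pro:mix}, the vector $(Y_i)$ is within $Cn2^{-\eps^{-1/8}}$ in total variation of a vector of independent variables with the stationary law. These variables are centered and have $L^p$ norms at most $C\ell^{1/2}$. By Lemma~\ref{lem:cum}, their covariance is $\ell\,\Sigma+O(\eps^{3/8})$.

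\medskip
3. Following Lindeberg, we replace these independent variables one at a time by the increments of $\bar Z$ on $[i\ell,(i+1)\ell]$. All the intermediate partial sums have $L^p$ norms at most $C\sqrt\tau$. Taylor's formula at order three bounds the total error by $\lesssim n(\eps^{3/8}+\ell^{3/2})\lesssim\eps^{1/16}$. Finally, moving the times $t_j$ back to their values costs $\lesssim\ell^{1/2}=\eps^{1/16}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:flow}]
1. We derive \eqref{eq:flow} for almost all $R\ge\lambda^{-2}$ such that $\cH(R)$ holds. The field $\hat f(t,x)=\sqrt R f(Rt,\sqrt Rx)$ is slow at scale $1$, and its covariance has bounded spatial derivatives of all orders, uniformly in $R$. For an integer $\tau\ge1$, write $\hat f_t=\hat f(t,\hat X_t)$ and
\[
\mathsf M=\int_0^\tau\hat f_t\cdot\dd\hat S_t,\qquad
\mathsf H=\frac12\Big(\mathsf M^2-\int_0^\tau|\hat f_t|^2\dd t\Big),\qquad
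\mathsf H'=\mathsf H\,\hat S^1_\tau-\mathsf M\int_0^\tau\hat f_t^1\,\dd t .
\]
Below, $m$ is a numerical constant that may increase from line to line. By Proposition~\ref{pro:shift}(b), discarding the martingales $N$ gives
\[
\sigma^{-2}\cA(\tau)=\bE_R\big(|\hat X_\tau|^2\,\mathsf H\big)+O(\tau^m\eps^4),\qquad
\sigma^{-3}\cB(\tau)=\bE_R\big(\hat X^1_\tau\,\mathsf H'\big)+O(\tau^m\eps^4).
\]
Define $\bar\cA(\tau)$ and $\bar\cB(\tau)$ by the same formulas, with $\bar Z$ in place of $Z$ and no error term.

Let $1/h$ be an integer, and replace all the integrals by Riemann sums with mesh $h$, evaluated at left endpoints. Since $\|\hat f_t-\hat f_s\|_p\le C|t-s|^{1/2}$, the Burkholder--Davis--Gundy inequality shows that the expectations change by $O(\tau^mh^{1/2})$, both for $Z$ and for $\bar Z$. After averaging over $\hat f$, we obtain smooth functions of $Z_0,Z_h,\dots,Z_\tau$. These functions and their derivatives up to order three are bounded by $C(\tau/h)^2(1+|z|)^4$. By Lemma~\ref{lem:gauss},
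\[
\sigma^{-2}|\cA(\tau)-\bar\cA(\tau)|+\sigma^{-3}|\cB(\tau)-\bar\cB(\tau)|\le C\tau^m\big(h^{1/2}+h^{-m}\eps^{1/16}\big).
\]
We now fix $m$, put $\gamma=1/(64m^2)$, and choose $1/h=\lceil\eps^{-1/(32m)}\rceil$ and $\tau=\lceil\eps^{-\gamma}\rceil$. Lemma~\ref{lem:deriv} gives
\[
2d\dot D_R=\bar\cA(\tau)/\tau+O(\sigma^2\eps^\gamma),\qquad \dot g_R=\bar\cB(\tau)/\tau+O(\sigma^3\eps^\gamma).
\]
It is shown in Appendix~\ref{app} that, with $\omega=1+1/R$,
\begin{equation}\label{eq:oneloop}
\bar\cA(\tau)=2d\beta g'^2\frac{\omega-D'}{\omega^2(\omega+D')^2}\,\tau+O(g'^2),\qquad
\bar\cB(\tau)=-\frac{\beta g'^3}{\omega^2(\omega+D')^2}\,\tau+O(|g'|^3).
\end{equation}
By \eqref{eq:primes} and $1/R\le2\eps$, replacing $(D',g',\omega)$ by $(D_R,g_R,1)$ costs $O(\eps^{3/2})$ in $\dot D$ and $O(\eps^2)$ in $\dot g$. Since $\gamma$ does not depend on $\delta$, we may choose $\delta=\gamma/18$. Then \eqref{eq:flow} holds with $c_0=\gamma/2$.

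\medskip
2. We solve the flow. Let $R_*=\sup\{R\ge1: D_r\le\kappa+3\text{ for all }r\in[1,R]\}$, which is well defined by \eqref{eq:init}. The hypothesis $\cH(R)$ holds for all $R<LR_*$, and we work in this range. There, $0\le D_R\le C$ by Proposition~\ref{pro:mom}.

For $R\le R_0:=\lambda^{-2}$, we have $\sigma^2=\lambda^2/2\kappa$. Lemma~\ref{lem:deriv} and \eqref{eq:init} give $|D_R-\kappa|\le C\lambda$ and $|g_R-\lambda|\le C\lambda^2$. For $R\ge R_0$, let $y=g^{-2}$, which starts in $[\frac1{2\eps},\frac3{2\eps}]$. As long as $y\le2/\eps$, \eqref{eq:flow} gives
\begin{equation}\label{eq:y}
\dot y=\frac{2\beta}{(1+D)^2}+O(\eps^{c_0}).
\end{equation}
As $2\beta\le1/\pi$ and $\eps\le\lambda^2$, it follows that $c\le\dot y\le1$. The derivative of $1/\eps$ equals $1$, so that $c/\eps\le y\le3/(2\eps)$ on the whole range. In particular $g>0$ and $g^2\asymp\eps$. The first equation in \eqref{eq:flow} then yields, for some $c\in(0,c_0/2]$,
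\[
\frac{\dd|D-1|}{\dd\log R}\le-c\,\eps\,|D-1|+C\eps^{1+c_0}.
\]
Since $\dot\eps=-\eps^2$, this integrates to
\[
|D_R-1|\le(\eps_R/\eps_{R_0})^c\big(|\kappa-1|+C\lambda^{2c_0}\big).
\]
For $\lambda$ small, we obtain $D_R\le\kappa+3$ for all $R<LR_*$, which forces $R_*=\infty$. This proves \eqref{eq:flow} and \eqref{eq:asym}. Finally $\dot y\to\beta/2$ by \eqref{eq:y}, whence $g_R^2\log R\to2/\beta$.
\end{proof}

\section{Proof of Theorems~\ref{thm:clt} and~\ref{thm:mob}}\label{sec:thms}

By Proposition~\ref{pro:flow}, $\cH(R)$ holds for every $R$. We apply the results of the previous sections with $R=T$ and $\bar R=\infty$, so that $\hat X_\theta=T^{-1/2}X_{\theta T}$ is the rescaled particle in the full environment. As $T\to\infty$, we have $\eps\sim1/\log T$.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Proposition~\ref{pro:mom} gives $\bE|\hat X_\theta-\hat X_{\theta'}|^4\le C|\theta-\theta'|^2$ for all $\theta,\theta'\ge0$. The processes $\hat X$ are thus tight. By \eqref{eq:asym} and \eqref{eq:primes}, $D'=1+O((\log T)^{-c})$. Lemma~\ref{lem:gauss}, applied to smooth compactly supported functions of $(\hat X_{t_1},\dots,\hat X_{t_J})$, shows that the finite-dimensional distributions converge to those of $\sqrt2\,W$. Applied to a multiple of $|\hat X_1|^2$, it gives $\bE|X_T|^2/T=2dD'+O(\eps^{1/16})$.
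\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mob}]
We apply Proposition~\ref{pro:shift} to a constant field, and then Lemma~\ref{lem:gauss} to the function $\hat X^1_1\hat S^1_1$:
\[
\lambda\mu(T)=T^{-1}\bE\big(X^1_T\,M(e_1)_T\big)=\sigma\,\bE\big(\hat X^1_1\hat S^1_1\big)+O(\eps^5)=g'+O(\sigma\eps^{1/16}).
\]
Since $3\delta<1/16$, the last error is $o(\eps^{1/2})$. By \eqref{eq:primes}, $\lambda\mu(T)=g_T+o((\log T)^{-1/2})$, and Proposition~\ref{pro:flow} concludes the proof.
\end{proof}

\appendix
\section{}\label{app}

We prove \eqref{eq:oneloop}, and we drop the primes on $D'$ and $g'$. Under the density $\cE\big(\sigma\int(\theta\hat f(t,\bar X_t)+Fe_1)\cdot\dd\bar S_t\big)_\tau$, the process $\bar X$ has the law of the solution of
\[
\dd Y_t=\big(g\theta\hat f(t,Y_t)+v\big)\dd t+\sqrt{2D}\,\dd W_t,\qquad Y_0=0,\qquad v=gFe_1 .
\]
Hence $\bar\cA(\tau)$ is the coefficient of $\theta^2$ in $\bE|Y_\tau|^2$ at $F=0$, and $\bar\cB(\tau)$ is the coefficient of $\theta^2F$ in $\bE Y^1_\tau$.

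The covariance of $\hat f$ has spatial Fourier transform $(1-|t|)_+\,k\otimes k\,|k|^{4-d}\ed^{-\omega|k|^2}$. Let $\psi(p)=D|p|^2-iv\cdot p$. By Duhamel's formula at second order, the coefficient of $\theta^2$ in $\bE\,\ed^{ip\cdot Y_\tau}$ is, for $\tau\ge1$,
\[
-g^2\ed^{-\tau\psi(p)}\int_0^1(\tau-t)(1-t)\int\dk\,|k|^{4-d}\ed^{-\omega|k|^2}\,(p\cdot k)\big(p\cdot k+|k|^2\big)\,\ed^{-t(\psi(p+k)-\psi(p))}\,\dd t .
\]
We have $\psi(p+k)-\psi(p)=D|k|^2+2D\,p\cdot k-iv\cdot k$. We expand to second order in $(p,v)$ and average over the direction of $k$. The first order term vanishes, and we are left with
\[
-\frac{g^2}d\int_0^1(\tau-t)(1-t)\int\dk\,|k|^{6-d}\ed^{-(\omega+tD)|k|^2}\Big(|p|^2\big(1-2tD|k|^2\big)+it|k|^2\,p\cdot v\Big)\dd t .
\]
Let
\[
I(D)=\frac1d\int_0^1(1-t)\int\dk\,|k|^{6-d}\ed^{-(\omega+tD)|k|^2}\dd t=\beta\int_0^1\frac{2(1-t)}{(\omega+tD)^3}\,\dd t=\frac{\beta}{\omega^2(\omega+D)} .
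\]
The part of the previous expression that is proportional to $\tau$ equals
\[
-g^2\tau\Big(|p|^2\big(I+2D\,\partial_DI\big)-i\,(p\cdot v)\,\partial_DI\Big).
\]
The remaining part does not depend on $\tau$ and has coefficients $O(g^2)$. Differentiating at $p=0$, we obtain $\bar\cA(\tau)=2dg^2(I+2D\,\partial_DI)\tau+O(g^2)$ and $\bar\cB(\tau)=g^3\tau\,\partial_DI+O(|g|^3)$. This is \eqref{eq:oneloop}.

\begin{thebibliography}{99}

\bibitem{AGKK} N.~V.~Antonov, N.~M.~Gulitskiy, P.~I.~Kakin, D.~A.~Kerbitskiy, \emph{Random walk on a rough surface: renormalization group analysis of a simple model}, Universe 9 (2023), arXiv:2302.03444.

\bibitem{ABK1} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi, \emph{Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift}, arXiv:2404.01115.

\bibitem{ABK2} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi, \emph{Anomalous scaling limit of a Brownian particle in a log-correlated potential}, arXiv:2610.12335.

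\bibitem{BHKT} R.~Baldasso, M.~Hil\'ario, D.~Kious, A.~Teixeira, \emph{Fluctuation bounds for symmetric random walks on dynamic environments via Russo--Seymour--Welsh}, arXiv:2304.05771.

\bibitem{BHT} O.~Blondel, M.~Hil\'ario, A.~Teixeira, \emph{Random walks on dynamical random environments with nonuniform mixing}, Ann. Probab. 48 (2020).

\bibitem{BP} T.~Bohr, A.~Pikovsky, \emph{Anomalous diffusion in the Kuramoto--Sivashinsky equation}, Phys. Rev. Lett. 70 (1993), 2892--2895.

\bibitem{CHT} G.~Cannizzaro, L.~Haunschmid-Sibitz, F.~Toninelli, \emph{$\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF}, Ann. Probab. 50 (2022).

\bibitem{Cho} T.~Chojecki, \emph{Passive tracer in non-Markovian, Gaussian velocity field}, arXiv:1802.03215.

\bibitem{CKR} G.~Conchon-Kerjan, D.~Kious, P.-F.~Rodriguez, \emph{Sharp threshold for the ballisticity of the random walk on the exclusion process}, arXiv:2409.02096.

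\bibitem{DD} V.~D\'emery, D.~S.~Dean, \emph{Perturbative path-integral study of active- and passive-tracer diffusion in fluctuating fields}, Phys. Rev. E 84 (2011), arXiv:1104.2402.

\bibitem{FW} G.~L.~Feltes, H.~Weber, \emph{Brownian particle in the curl of 2-d stochastic heat equations}, arXiv:2211.02194.

\bibitem{HM} M.~Hairer, J.~Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem{Huv} F.~Huveneers, \emph{Response to a small external force and fluctuations of a passive particle in a one-dimensional diffusive environment}, Phys. Rev. E 97 (2018), arXiv:1709.09008.

\bibitem{HS} F.~Huveneers, F.~Simenhaus, \emph{Evolution of a passive particle in a one-dimensional diffusive environment}, arXiv:2012.08394.

\bibitem{KLO} T.~Komorowski, C.~Landim, S.~Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.

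\bibitem{MS} O.~McBryan, T.~Spencer, \emph{On the decay of correlations in $SO(n)$-symmetric ferromagnets}, Comm. Math. Phys. 53 (1977).

\bibitem{Pol} J.~Polchinski, \emph{Renormalization and effective Lagrangians}, Nucl. Phys. B 231 (1984).

\bibitem{RV} F.~Redig, F.~V\"ollering, \emph{Random walks in dynamic random environments: a transference principle}, Ann. Probab. 41 (2013).

\end{thebibliography}

\end{document}
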